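\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Localization Thresholds for Multiparticle Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how strong an iid random potential on $\Z^d$ must be in order to localize $n$ particles with a finite-range interaction. For fermions and for bosons we prove that, in every dimension, a disorder strength $\exp(Cn^{1/4}\log n)$ suffices for spectral and dynamical localization at all energies. For any statistics, including distinguishable particles, $\exp(Cn^{1/2}\log n)$ suffices however strong the interaction is. An explicit threshold is also given for weak interactions. The transition amplitudes decay exponentially in the symmetrized distance, uniformly in time and in the volume, and they are already small at a distance polynomial in $n$. Resonant configurations cannot be avoided at these disorder strengths. They are controlled by a bound on the dimension which their occupation vectors can span.
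\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{On localization as the number of particles grows}

A fixed number $n$ of interacting particles is localized by a sufficiently strong random potential. This was proved by Aizenman and Warzel \cite{AW} with fractional moments, and by Chulaevsky and Suhov \cite{CS1} with multiscale analysis; see also \cite{KN,FW}. The main theorem of \cite{AW} gives exponential decay of the transition amplitudes in the Hausdorff distance, at strong disorder or at weak interaction. For smoother single-site distributions, sub-exponential decay in the more natural symmetrized distance was obtained in \cite{CS2}.

These proofs proceed by induction on $n$, and their constants deteriorate at each step. No rate for the disorder threshold is stated in \cite{AW}. The explicit threshold given for $d=1$ by Bringmann and Mendelson \cite{BM} is doubly exponential in $n$. Even the usual starting point, that no configuration in a box is resonant, requires a disorder at least exponential in $n$, because that is how the number of configurations grows.

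The dependence on $n$ is what separates these results from localization at positive density, as proposed in \cite{BAA}. For spin chains the latter is known under an assumption on the level statistics, and without it for special distributions of the couplings \cite{I,Bor}. For $d\ge2$ it is expected to be destroyed by avalanches \cite{DH}. One therefore expects the threshold to diverge with $n$. We show that it does so far more slowly than the number of configurations.

\subsection{Statement of the main result}

The Hilbert space of $k$ particles is $\ell^2(\Z^d)^{\otimes k}$ (distinguishable particles), or its symmetric or antisymmetric subspace (bosons or fermions). A \emph{configuration} is a vector of occupation numbers $\eta=(\eta_u)_{u\in\Z^d}$, with $\eta_u\le1$ for fermions. We write $P_\eta$ for the projection on the states with these occupation numbers. The Hamiltonian is
\begin{equation}\label{H}
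H=T+\sum_\eta\big(\lambda\,V\cdot\eta+U(\eta)\big)P_\eta ,\qquad V\cdot\eta=\sum_uV_u\eta_u ,
\end{equation}
where $T=-\sum_{j=1}^k(\Delta_j+2d)$ is the hopping term and $\lambda>0$. Its restriction to the states with all particles in $\Omega\subset\Z^d$ is denoted by $H_\Omega$. Distances in $\Z^d$ are taken in the $\ell^1$-norm. We assume:
\begin{itemize}
\item[{\bf A1}] The $V_u$ are iid, with a bounded density $\varrho$ and $\E|V_0|<\infty$.
\item[{\bf A2}] For some integer $\ell_U\ge1$, $U(\eta+\xi)=U(\eta)+U(\xi)$ whenever the supports of $\eta$ and $\xi$ are more than $\ell_U$ apart. The supremum $\|U\|_n$ of $|U|$ over configurations of at most $n$ particles is finite.
\end{itemize}
These conditions are weaker than those of \cite{AW}. For the interactions considered there, $\|U\|_n$ is at most a constant times $n$.

If $\eta$ and $\xi$ have their particles at $x_1,\dots,x_k$ and $y_1,\dots,y_k$, let
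\[
d_S(\eta,\xi)=\min_{\pi\in S_k}\sum_j|x_j-y_{\pi j}|,\qquad d_\infty(\eta,\xi)=\min_{\pi\in S_k}\max_j|x_j-y_{\pi j}| .
\]
Then $d_\infty\le d_S\le k\,d_\infty$, and both distances dominate the Hausdorff distance. Localization is expressed through the correlator
\begin{equation}\label{Q}
Q_\Omega(\eta,\xi)=\sup_{\|f\|_\infty\le1}\|P_\eta f(H_\Omega)P_\xi\| ,
\end{equation}
which bounds the transition amplitudes at all times.

\begin{theorem}\label{main}
Assume {\bf A1} and {\bf A2}. There is $C=C(d,\ell_U,\varrho)<\infty$ with the following property. Let $n\ge2$, and suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The particles are bosons or fermions, and
\[
\lambda\ \ge\ (1+\|U\|_n)\,\exp\big(C\,n^{1/4}\log n\big).
\]
\item[(b)] $\lambda\ge\exp\big(C\,n^{1/2}\log n\big)$, with no condition on the size of $U$.
\item[(c)] The one-particle operator $h=-\Delta+\lambda V$ satisfies
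\[
\sup_\Omega\E\Big[\sup_t|\langle\delta_u,e^{-ith_\Omega}\delta_v\rangle|\Big]\le A_1e^{-\mu_1|u-v|}
\]
for some $\mu_1>0$, and $\|U\|_n\le\exp(-Cn\log n)$. In this case $C$ also depends on $\lambda,A_1,\mu_1$.
\end{enumerate}
Then for every $k\le n$ and every $\Omega\subset\Z^d$:
\begin{enumerate}
\item Almost surely, $H_\Omega$ has a complete set of $k$-particle eigenfunctions which decay exponentially in $d_S$.
\item There are $A<\infty$ and $\mu>0$, independent of $k$ and $\Omega$, such that for all $k$-particle configurations
\begin{equation}\label{exp}
\E\,Q_\Omega(\eta,\xi)\le A\,e^{-\mu\,d_S(\eta,\xi)} .
\end{equation}
\item If $d_S(\eta,\xi)\ge n^C$, then
\begin{equation}\label{uniform}
\E\,Q_\Omega(\eta,\xi)\le\exp\big(-d_S(\eta,\xi)^{1/6}\big).
\end{equation}
\end{enumerate}
\end{theorem}

Part (a) is the principal result. Parts (b) and (c) are quantitative forms of the two regimes of \cite{AW}, in the setting of that paper. The one-particle bound in (c) is the standard consequence of fractional moment localization \cite{AM,A}.

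\subsection{Remarks on the threshold}

The constants $A$ and $\mu$ in \eqref{exp} depend on $n$, and we do not estimate them. The bound \eqref{uniform} has no such constants, and it shows that the particles stay within a distance polynomial in $n$. The exponent $1/6$ has not been optimized.

One would like to know the true growth of the threshold, and in particular whether a disorder polynomial in $n$ is enough. We do not settle this, and we prove no lower bound.

The following heuristic argument, which is not used below, suggests that the exponent $1/4$ is the correct one for $d\ge2$. We ignore powers of $\log n$. The lowest order at which a hopping process can nearly conserve the energy is $m\approx\log\lambda$, and its amplitude is then $\lambda^{-m}\approx e^{-m^2}$. To tune one such process into resonance, by a suitable placement of other particles, takes about $m^2$ particles. A collection of about $m^2$ resonant processes has a level spacing comparable to their amplitude, and may start an avalanche. Thus $n\approx m^4$ particles could build a thermal bubble at a typical location, and such bubbles are expected to be mobile \cite{DHMS}. For distinguishable particles the exchange of labels provides a small level spacing without any tuning, which points to the exponent $1/2$.

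\subsection{Comments on the proof}

The proof has two parts. The first is a finite-volume criterion (Theorem~\ref{criterion}). It needs information only on a length scale polynomial in $n$, and only with a probability of failure that is polynomially small. It comes from a multiscale analysis in the spirit of \cite{FS,vDK}, carried out in $\Z^d$ rather than in configuration space and for all particle numbers at once. The main point is a deterministic lemma, by which a few bad regions cannot release particles for a very long time. The decay is then made exponential by the doubling argument of \cite{AW,ASFH}, which at that stage costs nothing in $\lambda$.

The second part verifies the criterion (Proposition~\ref{small}). Let $\beta$ be a power of $n$ and $\lambda\approx\beta^{Cm}$. We eliminate the non-resonant configurations through successive Schur complements, a device used for one particle in \cite{IM}, and reveal the potential with increasing precision. There are three levels.
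\begin{enumerate}
\item At precision one, resonant configurations are more than $m$ steps apart.
\item At precision $\beta^{-Cm^2}$ they form clusters. Every new direction spanned by a cluster costs a probability $\beta^{-Cm^2}$, while a subspace of dimension $j$ holds at most $\beta^j$ configurations. Hence no cluster reaches dimension $m^2$, provided that $m^4\ge n$.
\item At precision $\beta^{-Cm^3}$ the clusters may resonate with each other, but fewer than $m$ of them can do so in independent directions.
\end{enumerate}
Outside the resulting networks an eigenfunction decays by a factor $\beta^{-Cm^4}$. This outweighs the number $\beta^n$ of configurations.

Sections~\ref{s:av}--\ref{s:small} contain these ingredients, which are assembled in Section~\ref{s:proof}. Two elementary lemmata are placed in the appendices.

\section{Averages over the potential}\label{s:av}

Unless stated otherwise $\Omega$ is finite, and configurations lie in $\Omega$ and have at most $n$ particles. For a set $B$ of $k$-particle configurations let $P_B=\sum_{\eta\in B}P_\eta$, and let $H_B$ be the restriction of $H$ to the range of $P_B$. Two configurations are \emph{neighbors} if $d_S=1$. The operator $T$ couples only neighbors, and $\|T\|\le2dn$. We write
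\[
\Lambda_L(u)=\{v:|v-u|\le L\},\qquad B_r(\eta)=\{\xi:d_\infty(\eta,\xi)\le r\},\qquad D_r=\big(2n(2r+1)^d\big)^n .
\]
The rank of $P_{B_r(\eta)}$ is at most $D_r$. Also, $G(z)=(H_\Omega-z)^{-1}$.

In Sections~\ref{s:av}--\ref{s:crit}, constants $C$ depend only on $d$, $\ell_U$ and an upper bound on $\|\varrho\|_\infty/\lambda$. Constants $C_*$ and $c$ may depend on $n$ and on the model. None of them depends on $\Omega$.

The first lemma is a Wegner estimate. The idea of shifting the potential on a set in which two balls have different particle numbers is due to Chulaevsky \cite{Ch,CS2}. We combine it with a count of roots, so that no smoothness of $\varrho$ is needed.

\begin{lemma}\label{wegner}
Let $r\ge1$, $\gamma>0$ and $E\in\R$. Then
\[
\Pp\big(\dist(E,\sigma(H_{B_r(\eta)}))\le\gamma\big)\le CD_r^6\gamma .
\]
If $d_\infty(\eta,\xi)>4nr$, the same bound holds for $\Pp\big(\dist(\sigma(H_{B_r(\eta)}),\sigma(H_{B_r(\xi)}))\le\gamma\big)$.
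\end{lemma}

\begin{proof}
For the second claim, join points of $\supp\eta\cup\supp\xi$ which are at most $2r$ apart. The components have diameter below $4nr$, so in one of them $\eta$ and $\xi$ have different particle numbers. Let $S$ be its $r$-neighborhood, so that $|S|\le D_r$. The number of particles in $S$ is constant on each of the two balls. Put $M=H_{B_r(\eta)}\otimes1-1\otimes H_{B_r(\xi)}$. For the first claim, take $M=H_{B_r(\eta)}-E$ and let $S$ be the $r$-neighborhood of $\supp\eta$.

In both cases $M$ is a matrix of size $N\le D_r^2$ which is affine in $V$. Adding $t$ to all $V_u$, $u\in S$, adds a nonzero integer multiple of $\lambda t$ to $M$. The ordered eigenvalues $e_i$ of $M$ are Lipschitz in $V$. So for each $i$ and almost every $V$ there is $u\in S$ with $|\partial_ue_i|\ge\lambda/|S|$.

Fix $u$ and the other variables. For all but finitely many $t$, $\det(M-t)$ is a nonzero polynomial in $V_u$ of degree at most $N$. The area formula therefore gives
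\[
\sum_i\int 1[\,|e_i|\le\gamma\,]\,|\partial_ue_i|\,dV_u\le2\gamma N^2 .
\]
Summing over $u$, the probability in question is at most $2\gamma N^2|S|^2\|\varrho\|_\infty/\lambda$.
\end{proof}

\begin{lemma}\label{apriori}
Let $u\in\supp\eta$, $v\in\supp\xi$ and $\operatorname{Im}z>0$. The conditional expectation of $\|P_\eta G(z)P_\xi\|^{1/3}$, given the potential off $\{u,v\}$, is at most $C_*$.
\end{lemma}

\begin{proof}
We use the weak $L^1$ bound of \cite[Prop.~3.2]{AENSS}, in the form stated in the proof of \cite[Thm.~2.1]{AW}. For unit vectors $\phi,\psi$, operators $N,M\ge0$ and a maximally dissipative $K$, the set of $(a,b)\in[-1,1]^2$ on which
\[
|\langle\phi,\sqrt N(aN+bM-K)^{-1}\sqrt M\psi\rangle|>t
\]
has measure at most a universal constant times $1/t$. The same holds with one variable.

Take for $N,M$ the number operators at $u,v$, multiplied by $\lambda R$. It follows that each matrix element of $P_\eta G(z)P_\xi$ exceeds $t$ with conditional probability at most $2\,\Pp(|V_0|>R)+C_*R/t$, for any $R\ge1$. With $R=\sqrt t$ this is at most $C_*t^{-1/2}$.
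\end{proof}

\section{Confinement for finite times}\label{s:conf}

Fix a time $\tau\ge4dn$. For sets of configurations with $\eta\in B\subset\cC$, define the \emph{leakage}
\[
\cL_\cC(\eta,B)=\sup_{|t|\le\tau}\|(1-P_B)e^{-itH_\cC}P_\eta\| .
\]
We write $\cL_\Omega$ if $\cC$ consists of all configurations in $\Omega$ with the given particle number.

\begin{definition}
A configuration $\eta$ is \emph{$(r,\tau)$-confined} in $\Omega$ if $\cL_\Omega(\eta,B_r(\eta))\le\tau^{-5}$.
\end{definition}

\subsection{Locality of the leakage}

\begin{lemma}\label{local}
\begin{enumerate}
\item Let $B\subset\cC'\subset\cC$, and suppose that all neighbors of $B$ in $\cC$ belong to $\cC'$. Then each of $\cL_\cC(\eta,B)$ and $\cL_{\cC'}(\eta,B)$ is at most $\tau^2$ times the other.
\item Let $\eta_i\in B_i$, and suppose that for $i\ne j$ the sites occupied in $B_i$ are more than $\ell_U+2$ away from those occupied in $B_j$. Then
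\[
\cL_\Omega\Big(\sum_i\eta_i,\sum_iB_i\Big)\le\tau^4\sum_i\cL_\Omega(\eta_i,B_i).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H_\cC=H_{\cC'}\oplus H_{\cC\setminus\cC'}+\Gamma$ with $\|\Gamma\|\le2dn$ and $\Gamma P_B=0$. By Duhamel's formula, the two evolutions of $P_\eta$ differ by at most $2dn\tau$ times either leakage. Since $1+2dn\tau\le\tau^2$, this proves the first claim.

For the second, let $\cC_i$ consist of $B_i$ and its neighbors. By {\bf A2}, the restriction of $H$ to $\sum_i\cC_i$ is the tensor sum of the $H_{\cC_i}$. For distinguishable particles it is a direct sum of copies of that operator. Its leakage is thus at most $\sum_i\cL_{\cC_i}(\eta_i,B_i)$. Now apply the first claim to the whole system and to each part.
\end{proof}

Given $r\ge1$, split $\eta$ into parts $\eta_i$ by joining particles at most $2r+\ell_U+2$ apart, and choose $x_i\in\supp\eta_i$. Lemma~\ref{local} gives, for $L\ge Cnr$,
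\begin{equation}\label{split}
\cL_\Omega(\eta,B_r(\eta))\le\tau^6\sum_i\cL_{\Omega\cap\Lambda_L(x_i)}(\eta_i,B_r(\eta_i)) .
\end{equation}

\subsection{From finite times to all times}

\begin{lemma}\label{solution}
Let $\eta$ be $(r,\tau)$-confined and $B=B_{r+1}(\eta)$. Let $\operatorname{Im}z\ge0$ and $\dist(z,\sigma(H_B))\ge\tau^{-1/2}$. If $P_B(H_\Omega-z)\psi=0$, then
\[
\|P_\eta\psi\|\le3\tau^{-1/2}\|P_{B_{r+2}(\eta)}\psi\| .
\]
\end{lemma}

\begin{proof}
The vector $\chi=(H_B-z)P_B\psi=-P_BT(1-P_B)\psi$ vanishes on $B_r(\eta)$, and $\|\chi\|\le2dn\|P_{B_{r+2}(\eta)}\psi\|$. With the contractions $W_t=e^{-it(H_B-z)}$, $t\ge0$, we have
\[
P_B\psi=W_tP_B\psi+i\int_0^tW_{t'}\chi\,dt' .
\]
Apply $P_\eta$ and average over $t\in[0,\tau]$. The average of $W_t$ has norm at most $2\tau^{-1/2}$. By Lemma~\ref{local}, $\|P_\eta W_{t'}\chi\|\le\tau^{-3}\|\chi\|$.
\end{proof}

\begin{corollary}\label{cor}
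Suppose that $\eta$ is $(r,\tau)$-confined with probability at least $1-p$.
\begin{enumerate}
\item If the same is true of $\xi$, and $d_\infty(\eta,\xi)>4n(r+1)$, then
\[
\E\,Q_\Omega(\eta,\xi)\le2p+CD_{r+2}^6\tau^{-1/2}.
\]
\item If $d_\infty(\eta,\xi)>r+1$ and $\operatorname{Im}z>0$, then
\[
\E\|P_\eta G(z)P_\xi\|^{1/6}\le C_*D_{r+2}^3\big(p^{1/2}+\tau^{-1/12}\big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For an orthonormal eigenbasis of $H_\Omega$,
\begin{equation}\label{eigsum}
Q_\Omega(\eta,\xi)\le\sum_\psi\|P_\eta\psi\|\,\|P_\xi\psi\| .
\end{equation}
Suppose that both configurations are confined, and that the spectra of their balls of radius $r+1$ are more than $2\tau^{-1/2}$ apart. Then Lemma~\ref{solution} applies to each $\psi$ at $\eta$ or at $\xi$, and the Schwarz inequality bounds the sum by $6\tau^{-1/2}D_{r+2}$. Otherwise we use $Q_\Omega\le1$ and Lemma~\ref{wegner}.

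For the second claim, apply Lemma~\ref{solution} to the vectors $G(z)P_\xi\phi$, and then use Lemma~\ref{apriori}. The event on which Lemma~\ref{solution} does not apply has probability at most $p+CD_{r+2}^6\tau^{-1/2}$. On it we use the Schwarz inequality and Lemma~\ref{apriori}.
\end{proof}

\subsection{Screening of bad regions}

In the next lemma nothing is assumed about the potential in the set $S$. It involves an induction on the number of particles, but the lengths only add up in the course of that induction.

\begin{lemma}\label{screen}
Let $S$ be a union of at most $K$ balls of radius $L$, and let $D=|\Omega|^n$ and $r\ge1$. Suppose that $\cL_\Omega(\eta,B_r(\eta))\le\varepsilon$ for all $\eta$ without particles in $S$. Then for all $\eta$
\[
\cL_\Omega(\eta,B_{r'}(\eta))\le(2D\tau^4)^{n+2}\varepsilon,\qquad r'=CK(L+n^2r).
\]
\end{lemma}

\begin{proof}
Call $\dist(u,S)$ the height of a particle at $u$. Let $I_a$ be the set of configurations whose particles all have height at most $a$. Put $g=2r+\ell_U+2$ and $\varepsilon_j=(2D\tau^4)^j\varepsilon$. We first show that
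\begin{equation}\label{inner}
\cL_\Omega(\eta,I_{a+r})\le\varepsilon_j\quad\text{if $\eta\in I_a$ has $j$ particles and $a\ge jng$.}
\end{equation}
This is trivial for $j=0$. Assume it for fewer than $j$ particles, and let $\xi\notin I_{a+r}$ have $j$ particles. Fewer than $n$ of them have height at most $a$. So one of the $n$ intervals $(a',a'+g]$ with $a'=((j-1)n+i)g$, $0\le i<n$, contains no height of $\xi$.

Write $\xi=\xi_1+\xi_2$ for the parts below and above this gap. Then $\xi_1$ has fewer than $j$ particles, and $\xi_2$ avoids $S$. Lemma~\ref{local} gives
\[
\cL_\Omega\big(\xi,\,I_{a'+r}+B_r(\xi_2)\big)\le\tau^4(\varepsilon_{j-1}+\varepsilon).
\]
Every configuration in $I_{a'+r}+B_r(\xi_2)$ has a particle of height above $a$, so $\eta$ is not among them. Hence $\|P_\xi e^{-itH_\Omega}P_\eta\|=\|P_\eta e^{itH_\Omega}P_\xi\|$ obeys the same bound. Summing over $\xi$ proves \eqref{inner}.

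Now let $\eta$ be arbitrary. It has a gap $(a,a+g]$ with $n^2g\le a\le(n^2+n)g$, which splits it as $\eta_1+\eta_2$. The set of sites of height at most $a+r+1$ has components of diameter at most $r'$. The evolution restricted to $I_{a+r+1}$ conserves the particle number in each component. Let $I'\subset I_{a+r}$ consist of the configurations for which these numbers agree with those of $\eta_1$. By \eqref{inner} and two applications of Lemma~\ref{local}(1), $\cL_\Omega(\eta_1,I')\le\tau^4\varepsilon_n$. Since $I'+B_r(\eta_2)\subset B_{r'}(\eta)$, Lemma~\ref{local}(2) finishes the proof.
\end{proof}

\section{A finite-volume criterion}\label{s:crit}

\begin{theorem}\label{criterion}
There is $C_1$, depending only on $d$, $\ell_U$ and an upper bound on $\|\varrho\|_\infty/\lambda$, with the following property. Let $Y\ge C_1n$ be an integer, and put
\[
\tau_0=Y^{3C_1n},\qquad p_0=Y^{-C_1}.
\]
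Suppose that for every $\Omega$ contained in a ball of radius $Y^4$, with probability at least $1-p_0$, all configurations are $(Y,\tau_0)$-confined in $\Omega$. Then the conclusions of Theorem~\ref{main} hold, with $Y^{103}$ in place of $n^C$.
\end{theorem}

\subsection{Induction on the scale}

Put
\[
r_j=Y^{5j+1},\qquad L_j=Y^3r_j,\qquad\tau_j=\tau_0^{Y^j},\qquad p_j=p_0^{(Y/2)^j}.
\]

\begin{lemma}\label{msa}
Under the hypothesis of Theorem~\ref{criterion}, let $\Omega$ lie in a ball of radius $L_j$. With probability at least $1-p_j$, all configurations are $(r_j,\tau_j)$-confined in $\Omega$.
\end{lemma}

\begin{proof}
Assume the claim for $j$, drop this index from $r,L,\tau,p$, and let $\Omega$ lie in a ball of radius $L_{j+1}$. Let $D=\max(|\Omega|^n,D_{r+2})$. If $C_1$ is large, then
\[
D\le\tau^{1/100},\qquad\tau^{-1/3}\le p,\qquad2|\Omega|\le p^{-1/2}.
\]
Call $x\in\Omega$ \emph{regular} if two conditions hold in $\Omega_x=\Omega\cap\Lambda_L(x)$. First, all configurations are $(r,\tau)$-confined. Second, the spectra of $H_{B_{r+1}(\eta)}$ and $H_{B_{r+1}(\xi)}$ are more than $2\tau^{-1/2}$ apart whenever $d_\infty(\eta,\xi)>4n(r+1)$. By Lemma~\ref{wegner}, $x$ is regular with probability at least $1-2p$.

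Let $x$ be regular, and let $\psi$ be a normalized eigenfunction of $H_{\Omega_x}$. The configurations at which Lemma~\ref{solution} does not apply are within $d_\infty$-distance $8nr$ of each other. At all the others,
\[
\|P_\eta\psi\|\le\tau^{-1/3}\max_{\eta'\in B_{r+2}(\eta)}\|P_{\eta'}\psi\| .
\]
If $d_\infty(\eta,\xi)>\hat r:=100Y^2r$, this can be iterated $15Y^2$ times starting from $\eta$ or from $\xi$. By \eqref{eigsum}, for all times,
\begin{equation}\label{boost}
\cL_{\Omega_x}(\eta,B_{\hat r}(\eta))\le D^2\tau^{-5Y^2}\le\tau^{-4Y^2}=\tau_{j+1}^{-4Y}.
\end{equation}

Regularity is independent for sites which are more than $2L$ apart. The probability of finding $Y$ irregular sites at such mutual distances is at most $(2p|\Omega|)^Y\le p_{j+1}$. If there are no such sites, all irregular sites lie in a union $S$ of at most $Y$ balls of radius $2L$.

Take the time to be $\tau_{j+1}$. Since $L\ge Cn\hat r$, \eqref{split} and \eqref{boost} show that Lemma~\ref{screen} applies with radius $\hat r$ and $\varepsilon=n\tau_{j+1}^{6-4Y}$. For $Y\ge C_1n$, the resulting leakage is at most $\tau_{j+1}^{-5}$, and the resulting radius is $CY(2L+n^2\hat r)\le r_{j+1}$.
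\end{proof}

By \eqref{split} and Lemma~\ref{msa}, for any finite $\Omega$ and any $\eta$,
\begin{equation}\label{conf}
\Pp\big(\eta\text{ is $(r_j,\tau_j^{1/3})$-confined in }\Omega\big)\ge1-np_j .
\end{equation}
Let $R=d_S(\eta,\xi)\ge Y^{103}$, and let $j\ge20$ be maximal with $Y^{5j+3}\le R$. Then $d_\infty(\eta,\xi)>4n(r_j+1)$, and Corollary~\ref{cor} gives
\[
\E\,Q_\Omega(\eta,\xi)\le p_j^{1/4}\le\exp\big(-(Y/2)^j\big).
\]
Since $(Y/2)^j\ge Y^{9j/10}\ge Y^{(5j+8)/6}>R^{1/6}$, this proves \eqref{uniform} in finite volumes.

\subsection{Exponential decay}

Here we follow the doubling argument of \cite[Sec.~6]{AW}. We show by induction on $k\le n$:
\begin{quote}
$(\mathrm X_k)$\quad There is $c>0$ such that, for large $r$, every $k$-particle configuration in any finite $\Omega$ is $(r,e^{cr})$-confined with probability at least $1-e^{-cr}$.
\end{quote}
By Corollary~\ref{cor}(1), these statements imply \eqref{exp} in finite volumes.

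Assume $(\mathrm X_j)$ for $j<k$. Let $\Phi(L)$ be the supremum of $\E\|P_\eta G(z)P_\xi\|^{1/6}$ over all finite $\Omega$, all $\operatorname{Im}z>0$, and all $k$-particle configurations such that
\[
d_\infty(\eta,\xi)\ge L/2\quad\text{and}\quad|u-v|\ge L\ \text{ for some }u\in\supp\eta,\ v\in\supp\xi .
\]
The function $\Phi$ is non-increasing, and it covers all pairs with $d_\infty\ge L$. By \eqref{conf} and Corollary~\ref{cor}(2), it decays faster than any power. The norm in its definition is symmetric in $\eta$ and $\xi$, because $H$ is real. We claim that for large $L$, with $\nu=2dk$,
\begin{equation}\label{double}
\Phi(2L+2)\le C_*L^{\nu}\Phi(L)^2+e^{-cL}.
\end{equation}

Take $\eta,\xi,u,v$ as in the definition of $\Phi(2L+2)$. Suppose first that one of the supports has diameter above $L/2$. That configuration splits into two nonempty parts more than $L/(2k)$ apart. By the induction hypothesis and Lemma~\ref{local}(2), it is confined with radius $\lfloor L/(5k)\rfloor$ for a time $e^{cL}$, except with probability $e^{-cL}$. Corollary~\ref{cor}(2) then gives the second term of \eqref{double}.

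Otherwise let $G_1,G_2$ be the resolvents in the disjoint sets $\Omega\cap\Lambda_L(u)$ and $\Omega\cap\Lambda_L(v)$. Two applications of the resolvent identity give
\[
\|P_\eta GP_\xi\|\le(2dn)^2\sum\|P_\eta G_1P_{\eta'}\|\,\|P_{\eta''}GP_{\xi''}\|\,\|P_{\xi'}G_2P_\xi\| ,
\]
with at most $C_*L^\nu$ terms. Here $\eta'$ has a particle at distance $L$ from $u$, and $\eta''$ has one at distance $L+1$. The same holds for $\xi',\xi''$ and $v$. The two sites at distance $L+1$ lie in neither ball, so we may average the middle factor over them by Lemma~\ref{apriori}. The outer factors are independent. Since the supports of $\eta$ and $\xi$ have diameter at most $L/2$, each outer factor contributes at most $\Phi(L)$. This proves \eqref{double}.

By \eqref{double}, the function $x(L)=4^\nu(C_*+2)L^\nu(\Phi(L)+e^{-cL/4})$ satisfies $x(2L+2)\le x(L)^2$. It is below one for large $L$. Hence $\Phi$ decays exponentially.

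To deduce $(\mathrm X_k)$, let $\Omega'$ be the $(r+1)$-neighborhood of $\supp\eta$ in $\Omega$. Except with probability $C_*r^d/\tau$, we have $|V_u|\le\tau$ on $\Omega'$, and so $\|H_{\Omega'}\|\le C_*\tau$. On this event, write $e^{-itH_{\Omega'}}$ as a Cauchy integral over the rectangle with sides $|\operatorname{Im}z|=1/\tau$ and $|\operatorname{Re}z|=C_*\tau+1$. The resolvent is bounded by $\tau$ there. So the expectation of $\cL_{\Omega'}(\eta,B_r(\eta))$ on this event is at most $C_*D_{r+1}\tau^2\Phi(r)$. With $\tau=e^{cr}$ and $c$ small, Lemma~\ref{local}(1) and Markov's inequality give $(\mathrm X_k)$.

\subsection{Infinite volumes and the spectrum}

This step is standard, cf.\ \cite[App.~B]{AW}. For infinite $\Omega$, the finite-volume operators converge to $H_\Omega$ in the strong resolvent sense. The supremum in \eqref{Q} may be restricted to continuous $f$ of compact support. So \eqref{exp} and \eqref{uniform} pass to the limit by Fatou's lemma.

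Almost surely, then, $\sum_\xi e^{\mu d_S(\eta,\xi)/2}Q_\Omega(\eta,\xi)<\infty$ for all $\eta$. The RAGE theorem excludes continuous spectrum. The vectors $1_{\{E\}}(H_\Omega)P_\eta\phi$ span the eigenspaces and decay exponentially. This completes the proof of Theorem~\ref{criterion}. \qed

\section{Resonances in a small region}\label{s:small}

An \emph{$l$-component} of a set of configurations is a connected component when points with $d_S\le l$ are joined.

\begin{proposition}\label{small}
There are an absolute constant $C_2$ and a constant $\beta_0(d,\varrho)$ with the following property. Let $\beta\ge\max(\beta_0,n^{10})$ be an integer and $|\Omega|\le\beta^{1/4}$. Suppose that
\begin{enumerate}
\item[(a)] the particles are bosons or fermions and $\lambda\ge(1+\|U\|_n)\beta^{C_2n^{1/4}}$, or
\item[(b)] $\lambda\ge\beta^{C_2n^{1/2}}$.
\end{enumerate}
Then with probability at least $1-\beta^{-1/5}$ the following holds for all normalized eigenfunctions $\psi$ of $H_\Omega$ with at most $n$ particles. Every $2$-component of
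\[
\cN(\psi)=\{\eta:\|P_\eta\psi\|>\beta^{-n}\}
\]
has $d_\infty$-diameter at most $C_2n^2$.
\end{proposition}

In this section $C$ denotes absolute constants, $X=\lambda V\in\R^\Omega$, and $\R^\Omega$ carries the Euclidean norm. There are at most $\beta^n$ configurations with a given particle number.

A \emph{move} of length $l$ is a difference of two configurations with $d_S=l$. It is an integer vector of $\ell^1$-norm at most $2l$. So there are at most $(2|\Omega|+1)^{2l}\le\beta^l$ moves of length at most $l$. The \emph{tube} of a subspace $F\subset\R^\Omega$ is
\[
\cT(F)=\{a\in\Z^\Omega:\|a\|_1\le2n,\ \dist(a,F)\le1/\beta\}.
\]
Lemma~\ref{tube} shows that $|\cT(F)|\le\beta^{\dim F}$, and that a tube generated by short moves has a small diameter.

\subsection{Arbitrary interactions}

The proof in case (b) shows the counting argument in its simplest form. Let $m=\max(4,\lceil\sqrt n\rceil)$ and $\kappa=\beta^{-4m}$. We may assume $\lambda\ge\beta^{10m}$. For a fixed particle number, put
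\[
R(E)=\{\eta:|X\cdot\eta+U(\eta)-E|\le\beta/\kappa\}.
\]
Let $H_\Omega\psi=E\psi$. For $\eta\notin R(E)$, the eigenvalue equation bounds $\|P_\eta\psi\|$ by $\kappa$ times its maximum over the neighbors of $\eta$. So $\|P_\eta\psi\|\le\kappa^{d_S(\eta,R(E))}$, and every point of $\cN(\psi)$ is within $m/4$ of $R(E)$. It therefore suffices to bound the diameters of the $m$-components of $R(E)$.

Start from a point $\eta_0$ of such a component, and put $F_i=\spn(\eta_0,\dots,\eta_i)$. If the component is not contained in $\cT(F_{i-1})$, it has a point $\eta_i\notin\cT(F_{i-1})$ which differs from a point of that tube by a move of length at most $m$. If this process ends before $\eta_m$ is chosen, the component is within $d_\infty$-distance $m^2$ of $\eta_0$, by Lemma~\ref{tube}.

There are at most $\beta^n(\beta^m\beta^m)^m\le\beta^{3m^2}$ possible sequences $\eta_0,\dots,\eta_m$. If all terms of a sequence lie in $R(E)$ for some $E$, then
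\[
|X\cdot(\eta_i-\eta_0)+U(\eta_i)-U(\eta_0)|\le2\beta/\kappa,\qquad i=1,\dots,m.
\]
The integer vectors $\eta_i-\eta_0$ are linearly independent, so they have an $m\times m$ minor of modulus at least one. Integrating over the corresponding coordinates bounds the probability by $(4\beta\|\varrho\|_\infty/(\kappa\lambda))^m\le\beta^{-5m^2}$. A union bound proves case (b).

\subsection{Elimination of non-resonant configurations}

We turn to case (a). Now each $P_\eta$ has rank one, so vectors are functions $\psi(\eta)$, and $\sum_\xi|T(\eta,\xi)|\le\beta$. Let $m$ be the smallest even integer with $m\ge\max(16,n^{1/4})$. With a large absolute integer $q$, to be fixed below, put
\[
\kappa=\beta^{-qm},\qquad\delta_1=\kappa^m,\qquad\delta_2=\kappa^{m^2/2},\qquad s=\delta_1/\beta,\qquad w=\beta^{-3m}.
\]
The constants $C$ do not depend on $q$. We may assume $\lambda\ge(1+\|U\|_n)\beta^{5qm}$.

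\begin{lemma}\label{schur}
Let $R$ be a set of $k$-particle configurations and $\theta\le\kappa^2$. Suppose that for all $(X,E)$ in a convex set, every $\psi$ with $(H_\Omega-E)\psi=0$ off $R$ satisfies
\begin{equation}\label{max}
|\psi(\eta)|\le\max_{\xi\in R}\theta^{d_S(\eta,\xi)}|\psi(\xi)|\quad\text{for all }\eta .
\end{equation}
Then on that set there are Hermitian matrices $\Sigma(X,E)$ on $\ell^2(R)$ such that $\Sigma\,\psi|_R=((H_\Omega-E)\psi)|_R$ for all such $\psi$. They satisfy
\begin{gather}
|\Sigma(\eta,\xi)|\le\beta\,\theta^{d_S(\eta,\xi)-1}\qquad(\eta\ne\xi),\label{off}\\
\big\|\Sigma(X+y,E+e)-\Sigma(X,E)-\operatorname{diag}(y\cdot\eta-e)\big\|\le\kappa\,(\|y\|+|e|).\label{lin}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{max}, the restriction of $H_\Omega-E$ to the complement of $R$ is invertible. So each $f\in\ell^2(R)$ has a unique extension $\Pi f$ which solves the equation off $R$, and $|\Pi(\eta,\xi)|\le\theta^{d_S(\eta,\xi)}$. Put $\Sigma=\Pi^*(H_\Omega-E)\Pi$. Its off-diagonal entries are those of $T\Pi$, which gives \eqref{off}.

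By Schur's test, $\Pi$ differs from the inclusion of $\ell^2(R)$ by at most $\sum_{l\ge1}(\beta\theta)^l\le2\beta\theta$ in norm. The derivative of $\Pi f$ vanishes on $R$, while $(H_\Omega-E)\Pi f$ is supported in $R$. Hence the derivative of $\Sigma$ in the direction $(y,e)$ is $\Pi^*\operatorname{diag}(y\cdot\eta-e)\Pi$. Integration gives \eqref{lin}, since $5n\beta\theta\le\kappa$.
\end{proof}

By iteration, \eqref{max} holds as soon as each $\eta\notin R$ has some $\xi\ne\eta$ with $|\psi(\eta)|\le\theta^{d_S(\eta,\xi)}|\psi(\xi)|$.

We reveal $X$ in stages. Partition $\R^\Omega$ into unit cubes, and these into cubes of side $s$. Let $X^1$ and $X^2$ be the lowest corners of the two cubes which contain $X$. Call a grid interval of length $l\in\{1,s\}$ \emph{light} if $X_u$ falls in it with probability less than $\|\varrho\|_\infty l/(\lambda\beta)$. The probability that $X_u$ lies in a light interval of length $l$ is at most
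\[
\Pp(|V_0|>\beta^{1/2})+4\|\varrho\|_\infty\beta^{-1/2}.
\]
We discard the cubes which have a light side, at a cost $O(\beta^{-1/4})$. Conditioned on any remaining cube of side $l$, the $X_u$ are independent with densities at most $\beta/l$.

\medskip\noindent\emph{First level.}
We also discard the unit cubes for which some nonzero move $b$ of length at most $m$ has
\[
|X^1\cdot b|\le2\|U\|_n+4\beta\kappa^{-4}.
\]
By our assumption on $\lambda$, they have probability at most $1/\beta$.

For a particle number $k$ and an energy $E_0\in\delta_2\Z$, define
\[
R_1=\{\eta:|X^1\cdot\eta+U(\eta)-E_0|\le2\beta\kappa^{-4}\}.
\]
Distinct points of $R_1$ have $d_S>m$. Given the unit cube, the number of pairs $(k,E_0)$ with $R_1\ne\emptyset$ is at most
\begin{equation}\label{energies}
n\beta^n(4\beta\kappa^{-4}/\delta_2+1)\le\beta^{Cm^4}\kappa^{-m^2}.
\end{equation}
For $X$ in the unit cube, $|E-E_0|\le1$ and $\eta\notin R_1$, the diagonal entry of $H_\Omega-E$ has modulus at least $\beta\kappa^{-4}$. So Lemma~\ref{schur} applies to $R_1$ with $\theta=\kappa^4$. We call the resulting matrix $\Sigma_1$.

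\medskip\noindent\emph{Second level.}
Define
\[
R_2=\{\eta\in R_1:|\Sigma_1(X^2,E_0)(\eta,\eta)|\le2\delta_1\}.
\]
Let $X$ lie in the cube of side $s$, and let $|E-E_0|\le s$. By \eqref{lin}, the diagonal entries of $\Sigma_1(X,E)$ are at most $3\delta_1$ in modulus on $R_2$, and at least $\delta_1$ on $R_1\setminus R_2$. If $\psi$ solves the equation off $R_2$ and $\eta\in R_1\setminus R_2$, then by \eqref{off}
\[
|\psi(\eta)|\le\delta_1^{-1}\sum_{\xi\in R_1\setminus\{\eta\}}\beta\kappa^{4d_S(\eta,\xi)-4}|\psi(\xi)|\le\max_{\xi\ne\eta}\kappa^{2d_S(\eta,\xi)}|\psi(\xi)| .
\]
The last step uses $\delta_1^{-1}\beta\kappa^{-4}\sum_{l>m}(\beta\kappa^2)^l\le1$. So Lemma~\ref{schur} applies to $R_2$ with $\theta=\kappa^2$. We call the resulting matrix $\Sigma_2$.

The $m^2$-components of $R_2$ are called \emph{clusters}. They are determined by $X^2$, $k$ and $E_0$.

\medskip\noindent\emph{Third level.}
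A cluster $\cK$ is \emph{resonant} if the block of $\Sigma_2(X,E_0)$ on $\ell^2(\cK)$ has an eigenvalue in $[-2\delta_2,2\delta_2]$.

\subsection{The dimension spanned by the clusters}

\begin{definition}\label{seq}
A \emph{resonant sequence} of length $j$ consists of a configuration $\eta_0$ and vectors $a_1,\dots,a_j$ such that, with $F_i=\spn(\eta_0,a_1,\dots,a_i)$:
\begin{enumerate}
\item $\dist(a_i,F_{i-1})>w$;
\item $a_i\in\cT(F_{i-1})+b_i$, where the $b_i$ are moves of total length at most $2m^4$;
\item $a_i=\xi_i-\xi_i'$ with $\xi_i,\xi_i'\in R_2$, and those $\xi_i'$ which are not in $\cT(F_j)$ all coincide.
\end{enumerate}
\end{definition}

\begin{lemma}\label{rank}
Let $q$ be large, and condition on a unit cube which was not discarded. With probability at least $1-1/\beta$ there is no resonant sequence of length $m^2$, for any $k$ and $E_0$.
\end{lemma}

\begin{proof}
We count the candidates without reference to $R_2$.
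\begin{itemize}
\item There are at most $\beta^{2n}$ choices for $\eta_0$ and the exceptional $\xi'$.
\item There are at most $\beta^{m^2+2m^4}$ choices for the moves and their lengths.
\item For each $i$ we choose two further points, each among at most $\beta^{m^2+1}+1$.
\end{itemize}
The total is at most $\beta^{Cm^4}$.

Fix $k$, $E_0$ and a candidate whose points $\xi_i,\xi_i'$ lie in $R_1$. Let $Z$ be the set of $X$ in the unit cube for which the diagonal entries of $\Sigma_1(X,E_0)$ at all these points are at most $3\delta_1$ in modulus. The candidate can be a resonant sequence only if $X\in Z$. If $y$ is the difference of two points of $Z$, then \eqref{lin} gives
\[
|a_i\cdot y|\le12\delta_1+2\kappa\|y\|\qquad\text{for all }i.
\]

The matrix with rows $a_i$ has $m^2$ singular values. Their product is at least $w^{m^2}$, and each is at most $2nm\le\beta$. Hence the larger half of them are at least $w^2/\beta$. Let $W\subset F:=\spn(a_1,\dots,a_{m^2})$ be the corresponding singular subspace, of dimension $m^2/2$. If the orthogonal projection $\pi_Fy$ lies in $W$, then
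\[
\|\pi_Fy\|\le\beta^{6m+2}(12\delta_1+2\kappa\|y\|)\le\beta^{7m}\delta_1+\|y\|/(2\beta).
\]
Lemma~\ref{ball} gives $\Pp(Z)\le\beta^{Cm^3}\kappa^{m^3/2}$. Together with \eqref{energies}, the total probability is at most
\[
\beta^{Cm^4}\kappa^{m^3/2-m^2}\le\beta^{(C-q/4)m^4}.\qedhere
\]
\end{proof}

The event in Lemma~\ref{rank} depends only on $X^2$. We assume from now on that it occurs. Fix a root $\zeta_\cK$ in each cluster, and fix a rule, depending only on $X^2,k,E_0$, for all choices made below. Starting from $F=\spn(\eta_0)$ with $\eta_0\in R_2$, we enlarge $F$ by two operations.

\medskip\noindent\emph{Closing $F$.}
Suppose that some cluster $\cK$ has $\dist(\conv\cK,F)\le1/(2\beta)$, and contains a point $\xi$ with $\dist(\xi-\zeta_\cK,F)>w$. Since $\cK$ is connected, such a $\xi$ can be chosen within $d_S\le m^2$ of a point $\xi'\in\cK$ with $\dist(\xi'-\zeta_\cK,F)\le w$. Add $\xi-\zeta_\cK$ to $F$. Repeat this until $\cK$ has no such point, and then go on to the next such cluster. At the end, $F$ has the following property:
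\begin{equation}\label{closed}
\begin{gathered}
\text{if }\dist(\conv\cK,F)\le1/(2\beta),\text{ then }\cK\subset\cT(F),\text{ and}\\
\dist(\xi,F)\le\dist(\conv\cK,F)+2w\ \text{ for all }\xi\in\cK .
\end{gathered}
\end{equation}

\noindent\emph{A hop.}
Let $\xi'\in R_2\cap\cT(F)$ and $\xi\in R_2$. If $\dist(\xi,F)>w$, add $\xi-\eta_0$ to $F$. Then close $F$. Afterwards the whole cluster of $\xi$ is within $3w$ of $F$, by \eqref{closed}. The length of the hop is $d_S(\xi',\xi)$.

\medskip
Suppose that the hops have total length at most $m^4$. Then the vectors added so far form a resonant sequence at every moment at which there are at most $m^2$ of them. Indeed, the moves $b_i$ are the differences $\xi-\xi'$, and those used in closing have total length at most $m^2\cdot m^2$. Each subtracted point is $\eta_0$, or the root of a cluster already in the tube, or the root of the cluster under treatment.

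By Lemma~\ref{rank}, fewer than $m^2$ vectors are ever added. So by Lemma~\ref{tube},
\begin{equation}\label{bounded}
\dim F\le m^2,\qquad d_\infty(\eta_0,\xi)\le2m^4\ \text{ for all $k$-particle configurations }\xi\in\cT(F).
\end{equation}
In particular, closing $\spn(\eta_0)$ shows that every cluster has at most $\beta^{m^2}$ points and $d_\infty$-diameter at most $2m^4$.

\subsection{Resonances between clusters}

A \emph{link} is a sequence of clusters $\cK^0,\dots,\cK^p$, consecutive ones being distinct, together with points $\xi_i'\in\cK^{i-1}$ and $\xi_i\in\cK^i$ such that $\sum_id_S(\xi_i',\xi_i)\le m^3$. Distinct clusters are more than $m^2$ apart, so $p<m$. Hence at most $\beta^{Cm^3}$ links start from a given cluster. If $\cK^0\subset\cT(F)$, we can \emph{follow} the link by performing its hops in order.

A \emph{chain} consists of a point $\eta_0\in R_2$ and $m$ links, with subspaces $F^0\subset\dots\subset F^m$ defined as follows. The space $F^0$ is obtained by closing $\spn(\eta_0)$. The $j$-th link must start from a cluster in $\cT(F^{j-1})$ and end at a cluster $\cK_j$ with
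\begin{equation}\label{new}
\dist(\conv\cK_j,F^{j-1})>1/(2\beta).
\end{equation}
Following it produces $F^j$. The hops of a chain have total length at most $m^4$, so \eqref{bounded} applies. The chains are determined by $X^2,k,E_0$, and there are at most $\beta^n(\beta^{m^2}\beta^{Cm^3})^m\le\beta^{Cm^4}$ of them.

\begin{lemma}\label{chain}
Let $q$ be large. Condition on a cube of side $s$ which was not discarded and for which the event of Lemma~\ref{rank} occurs. With probability at least $1-1/\beta$ there is no chain in which $\cK_1,\dots,\cK_m$ are all resonant, for any $k$ and $E_0$.
\end{lemma}

\begin{proof}
Fix $k$, $E_0$ and a chain. For each $j$, fix the index of one of the ordered eigenvalues of the block on $\cK_j$. There are at most $\beta^{m^3}$ choices of these indices. Let $Z$ be the set of $X$ in the cube for which all $m$ chosen eigenvalues lie in $[-2\delta_2,2\delta_2]$.

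Let $y$ be the difference of two points of $Z$. By \eqref{lin} and the min-max principle, the change of the $j$-th chosen eigenvalue lies between $\min_{\xi\in\cK_j}y\cdot\xi$ and $\max_{\xi\in\cK_j}y\cdot\xi$, up to an error $\kappa\|y\|$. So there are $g_j\in\conv\cK_j$, depending on the two points, with
\begin{equation}\label{gj}
|g_j\cdot y|\le4\delta_2+\kappa\|y\| .
\end{equation}

The set $\conv\cK_j$ is within $3w$ of $F^j$. By \eqref{new}, its projection on $F^j\ominus F^{j-1}$ is a convex set at distance at least $1/(4\beta)$ from the origin. Hence there is a unit vector $c_j\in F^j\ominus F^{j-1}$, depending only on the chain, such that
\[
c_j\cdot g\ge1/(4\beta)\qquad\text{for all }g\in\conv\cK_j .
\]
The $c_j$ are orthonormal. Let $W$ be their span, and let $F=F^m$.

Suppose that $\pi_Fy=\sum_it_ic_i\in W$. Replacing $g_j$ in \eqref{gj} by its projection on $F^j$ gives the triangular system
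\[
\Big|\sum_{i\le j}t_i\,c_i\cdot g_j\Big|\le4\delta_2+4w\|y\|,\qquad j=1,\dots,m .
\]
Its coefficients are at most $n$ in modulus, and the diagonal ones are at least $1/(4\beta)$. Therefore
\[
\|\pi_Fy\|\le(1+4\beta n)^m(4\delta_2+4w\|y\|)\le4\beta^{2m}\delta_2+\|y\|/(2\beta).
\]
Lemma~\ref{ball} gives
\[
\Pp(Z)\le\beta^{3m^2}(4\beta^{2m}\delta_2/s)^m\le\beta^{Cm^2}\kappa^{m^3/2-m^2}.
\]
Summing over the indices, the chains and \eqref{energies}, the total is at most $\beta^{Cm^4}\kappa^{m^3/2-2m^2}\le\beta^{(C-q/4)m^4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}(a)]
Fix $q$ so that Lemmata~\ref{rank} and \ref{chain} hold. The events we have excluded have total probability at most $\beta^{-1/5}$ if $\beta_0$ is large.

Join two resonant clusters if there is a link between them, and call the components \emph{networks}. Take $\eta_0$ in a network and start building a chain, always choosing a link which ends at a resonant cluster satisfying \eqref{new}. By Lemma~\ref{chain} this stops after fewer than $m$ links, at some closed subspace $F$. At that point, by \eqref{closed}, a resonant cluster which is linked to a cluster in $\cT(F)$ lies in $\cT(F)$ itself. So the whole network lies in $\cT(F)$. By \eqref{bounded}, its $d_\infty$-diameter is at most $4m^4$.

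Let $\psi$ be a normalized eigenfunction with eigenvalue $E$, and choose $E_0\in\delta_2\Z$ with $|E-E_0|\le\delta_2/2$. Then $\Sigma_2(X,E)\psi|_{R_2}=0$. If $\cK$ is not resonant, \eqref{lin} shows that its block in $\Sigma_2(X,E)$ has an inverse of norm at most $1/\delta_2$. By \eqref{off},
\begin{equation}\label{third}
\max_\cK|\psi|\le\frac{|\cK|}{\delta_2}\max_{\eta\in\cK}\sum_{\xi\in R_2\setminus\cK}\beta\kappa^{2d_S(\eta,\xi)-2}|\psi(\xi)|\le\max_{\eta\in\cK,\ \xi\in R_2\setminus\cK}\kappa^{d_S(\eta,\xi)}|\psi(\xi)| .
\end{equation}
The last step uses $\beta^{m^2+1}\delta_2^{-1}\kappa^{-2}\sum_{l>m^2}(\beta\kappa)^l\le1$.

Let $\tilde d$ be the path distance obtained from $d_S$ by contracting each cluster to a point, and let $R_3$ be the union of the resonant clusters. Combine \eqref{max} for $R_2$ with iterations of \eqref{third}. This gives
\[
|\psi(\eta)|\le\kappa^{\tilde d(\eta,R_3)} .
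\]
Since $\kappa^{m^3/4}\le\beta^{-n}$, each point of $\cN(\psi)$ is within $\tilde d<m^3/4$ of a resonant cluster.

If two points of $\cN(\psi)$ have $d_S\le2$, the corresponding clusters have $\tilde d\le m^3$, so they are equal or linked. Thus a $2$-component of $\cN(\psi)$ is within $\tilde d<m^3/4$ of a single network. A shortest path of that length meets at most $m$ clusters, each of diameter at most $2m^4$. So the component has $d_\infty$-diameter at most $Cm^5\le C_2n^2$.
\end{proof}

\section{Proof of the main result}\label{s:proof}

It remains to verify the hypothesis of Theorem~\ref{criterion}. Let $\Omega$ lie in a ball of radius $Y^4$, where $Y$ is chosen below. Constants $C$ are now as in Theorem~\ref{main}.

\subsection{Strong disorder}

In cases (a) and (b) we have $\lambda\ge1$, so $C_1$ can be taken independent of $\lambda$. Put $r=\lceil C_2n^2\rceil+1$, and let $Y$ be the smallest integer with $Y\ge\max(C_1n,4nr)$. Then $Y\le Cn^3$, and $D:=\max(|\Omega|^n,D_r)\le Y^{Cn}$. Let $\beta=Y^\nu$, with a large integer $\nu$ independent of $n$. The conditions on $\lambda$ in Proposition~\ref{small} then follow from those in Theorem~\ref{main}.

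Suppose that the event of Proposition~\ref{small} occurs. Let $H_\Omega\psi=E\psi$ with $\|\psi\|=1$, and let $\|P_\eta\psi\|>\beta^{-n/2}$. Let $B\subset B_r(\eta)$ consist of the $2$-component of $\eta$ in $\cN(\psi)$ and its neighbors. The commutator $[T,P_B]$ involves only configurations at distance $1$ or $2$ from this component, and these are not in $\cN(\psi)$. So
\[
\|(H_\Omega-E)P_B\psi\|\le2dnD^{1/2}\beta^{-n},
\]
and therefore
\[
\dist\big(E,\sigma(H_{B_r(\eta)})\big)\le2dnD^{1/2}\beta^{-n/2}.
\]

By Lemma~\ref{wegner}, except with probability $D^C\beta^{-n/2}$, there is no $E$ for which this holds at two configurations with $d_\infty>Y$. Then $\|P_\eta\psi\|\,\|P_\xi\psi\|\le\beta^{-n/2}$ for all such pairs and all $\psi$. By \eqref{eigsum}, for all $\eta$ and all times,
\[
\cL_\Omega(\eta,B_Y(\eta))\le D^2\beta^{-n/2}.
\]
For large $\nu$ this is at most $\tau_0^{-5}$, and the total probability of failure is at most $p_0$.

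\subsection{Weak interaction}

In case (c) take $Y=\lceil C'n^2\rceil$ with $C'$ large. Except with probability $|\Omega|^2A_1e^{-\mu_1Y/2}\le p_0$, all one-particle amplitudes over distances larger than $Y$ are at most $e^{-\mu_1Y/2}$ at all times.

For $U=0$ the evolution on $\ell^2(\Omega)^{\otimes k}$ is a tensor product. So for every statistics its leakage from $B_Y(\eta)$ is at most $|\Omega|^ne^{-\mu_1Y/2}\le\tau_0^{-5}/2$. By Duhamel's formula, adding $U$ changes the evolution up to time $\tau_0$ by at most $\tau_0\|U\|_n$. The criterion is therefore satisfied if $\|U\|_n\le\tau_0^{-6}/2$. This follows from $\|U\|_n\le\exp(-Cn\log n)$.

In all three cases $Y^{103}\le n^C$, and Theorem~\ref{main} is proved. \qed

\appendix

\section{Lattice points near a subspace}

In both appendices $\beta$ and $\Omega$ are as in Proposition~\ref{small}.

\begin{lemma}\label{tube}
\begin{enumerate}
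\item For every subspace $F$, $|\cT(F)|\le\beta^{\dim F}$.
\item Let $\eta_0$ be a $k$-particle configuration, and let $F_i=\spn(\eta_0,a_1,\dots,a_i)$. Suppose that $a_i\in\cT(F_{i-1})+b_i$ for $1\le i\le j$, where the $b_i$ are moves of total length at most $L$. Then every $k$-particle configuration $\xi\in\cT(F_j)$ has $d_\infty(\eta_0,\xi)\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projections on $F$ of the points of $\cT(F)$ have norm at most $2n$, and they are at least $1/2$ apart. Comparing volumes, there are at most $(8n+1)^{\dim F}$ of them.

For the second claim, write each move as a sum of displacements of single particles, with total length equal to that of the move. Join the two endpoints of each displacement. This partitions $\Omega$ into blocks $S$ of diameter at most $L$. Consider the linear forms
\[
\varphi_S(a)=k\sum_{u\in S}a_u-\Big(\sum_{u\in S}\eta_{0,u}\Big)\sum_{u\in\Omega}a_u .
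\]
They vanish on $\eta_0$ and on all $b_i$. They have integer coefficients and norm at most $n|\Omega|^{1/2}<\beta$. So if they vanish on a subspace, they also vanish on its tube. By induction they vanish on $F_j$, and hence on $\xi$. Thus $\xi$ and $\eta_0$ have the same number of particles in every block.
\end{proof}

\section{A small ball estimate}

\begin{lemma}\label{ball}
Let $X_u$, $u\in\Omega$, be independent, each taking values in an interval of length $l$ with density at most $\beta/l$. Let $W\subset F\subset\R^\Omega$ be subspaces, and let $Z\subset\R^\Omega$ be measurable. Suppose that every difference $y$ of two points of $Z$ with $\pi_Fy\in W$ satisfies
\[
\|\pi_Fy\|\le\delta+\|y\|/(2\beta).
\]
Then $\Pp(X\in Z)\le\beta^{3\dim F}(\delta/l)^{\dim W}$.
\end{lemma}

\begin{proof}
Let $f=\dim F$ and $J=\dim W$. Let $O$ be a matrix whose columns form an orthonormal basis of $F$. Choose a set $I\subset\Omega$ of $f$ rows for which $|\det O_I|$ is maximal. By Cramer's rule the entries of $OO_I^{-1}$ are at most one in modulus, so $\|O_I^{-1}\|\le|\Omega|\le\beta$. Hence $\pi_F$ maps $\R^I$ bijectively onto $F$, and $\|y\|\le\beta\|\pi_Fy\|$ for $y\in\R^I$. Let $W'\subset\R^I$ be the preimage of $W$.

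Condition on the coordinates outside $I$. By the hypothesis, every section of $Z$ parallel to $W'$ has diameter at most $2\beta\delta$. The remaining coordinates range over a cube of diameter at most $\beta l$. So the part of $Z$ in this cube has $f$-dimensional Lebesgue measure at most $(2\beta\delta)^J(\beta l)^{f-J}$. The joint density is at most $(\beta/l)^f$, and the claim follows.
\end{proof}

\end{document}
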